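\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\Kh{\mathit{Kh}}
\def\rKh{\widetilde{\mathit{Kh}}}
\def\slk{\mathit{sl}}
\def\tb{\mathit{tb}}
\def\Sym{\operatorname{Sym}}
\def\Diff{\operatorname{Diff}}
\def\inn{\mathrm{in}}
\def\out{\mathrm{out}}

\begin{document}

\title{An effective transverse invariant from Khovanov homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We define an invariant of transverse knots in reduced Khovanov homology, two
homological degrees above Plamenevskaya's class, and prove that it is
effective. Together with the self-linking number it classifies transverse
twist knots. It also detects a large class of negative flypes, including those
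in the examples of Birman and Menasco.
\end{abstract}

\maketitle

\section{Introduction}

A link in $\R^3$ is \textit{transverse} if it crosses the planes
$\ker(dz-y\,dx)$ positively at every point. Any transverse link is transversely
isotopic to a closed braid \cite{Ben}. Two closed braids are transversely
isotopic exactly when they are related by braid relations, conjugation and
positive stabilization \cite{OSh,Wr}. The classical invariant is the
\textit{self-linking number}, which for an $n$-braid of writhe $w$ is
$\slk=w-n$. An invariant is called \textit{effective} if it separates some pair
of transverse knots with the same smooth type and self-linking number.

Khovanov homology \cite{Kh1} is known to constrain the classical invariants of
contact knot theory. Plamenevskaya \cite{Pla} used it to bound $\slk$. Ng
\cite{Ng} showed that for a Legendrian link it vanishes in homological degree
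$h$ and quantum degree $q$ whenever $q-h<\tb$, and deduced the maximal
Thurston--Bennequin number of every alternating link. Since \cite{Pla} it has
been asked whether Khovanov homology sees anything \textit{beyond} the classical
invariants. The candidates include:
\begin{itemize}
\item Plamenevskaya's class $\psi\in\Kh^{0,\slk}$, which agrees on the pairs of
transverse knots found by Birman and Menasco \cite{BM,Pla};
\item Wu's analogues of $\psi$ in $\mathfrak{sl}(N)$ homology \cite{Wu};
\item the filtered and cohomotopy refinements of Lipshitz, Ng and Sarkar
\cite{LNS}, of which the first is unchanged by negative flypes;
\item Collari's classes in deformed Khovanov homology \cite{Col};
\item an odd analogue of $\psi$ \cite{MdO}.
\end{itemize}
None of these papers finds a pair of transverse knots that its invariant
separates. By contrast, effective invariants are known in knot Floer homology
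\cite{NOT,OSt} and in knot contact homology \cite{Ng2}.

The classes listed above all have homological degree $0$. In this paper we
look in degree $2$. To a braid word $\beta$ with a basepoint we attach an
explicit cycle, a sum over pairs of positive crossings, and so a class
\[
\upsilon(\beta)\in\rKh^{\,2,\,\slk+4}(\beta)
\]
in reduced Khovanov homology with integer coefficients. For the push-off of a
Legendrian knot with rotation number zero, $\psi$ lies on Ng's line $q-h=\tb$,
and $\upsilon$ lies on the line $q-h=\tb+2$.

\begin{theorem}[invariance]\label{thm:inv}
If the closures of $\beta$ and $\beta'$ are transversely isotopic knots, then
some smooth isotopy between them induces an isomorphism taking
$\upsilon(\beta)$ to $\pm\upsilon(\beta')$. The class $\upsilon$ vanishes for
negative stabilizations. Up to sign it is preserved by the cobordism maps that
delete a positive crossing or insert a negative one.
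\end{theorem}

Let $K_m$ be the positive twist knot with $2m+1$ crossings, so that $K_2$ and
$K_3$ are $5_2$ and $7_2$ up to mirroring.

\begin{theorem}[effectiveness]\label{thm:eff}
For $m\geq2$ there are $\lceil m/2\rceil$ transverse knots of type $K_m$ with
$\slk=1$ such that no smooth isotopy between two of them takes $\upsilon$ to
$\pm\upsilon$. In particular $\upsilon$ is effective.
\end{theorem}

Etnyre, Ng and V\'ertesi \cite{ENV} proved that $K_m$ has exactly
$\lceil m/2\rceil$ transverse representatives with $\slk=1$, and that every
other transverse twist knot is determined by its smooth type and $\slk$. Hence:

\begin{corollary}
A transverse twist knot is determined by its smooth type, $\slk$ and $\upsilon$.
\end{corollary}

The class also detects the move that is the usual source of transversely
nonsimple knots. For an oriented knot $K$, let $\Sym(K)$ be the group of isotopy
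classes of diffeomorphisms of $(S^3,K)$ that preserve both orientations.

\begin{theorem}\label{thm:flype}
Let $n\geq3$ and $v\geq2$, and let $P,Q$ be positive words in
$\sigma_1,\dots,\sigma_{n-2}$, each containing $\sigma_{n-2}$. The negative flype
\[
P\,\sigma_{n-1}^{v}\,Q\,\sigma_{n-1}^{-1}\ \longrightarrow\
P\,\sigma_{n-1}^{-1}\,Q\,\sigma_{n-1}^{v}
\]
does not take $\upsilon$ to $\pm\upsilon$, for a basepoint on strand $n-2$ just
before $P$. If the closure is a knot with trivial $\Sym$, then the two closed
braids are not transversely isotopic.
\end{theorem}

This applies to all of the Birman--Menasco pairs; see
Section~\ref{sec:flypes}. Taking transverse push-offs, we also obtain an
effective invariant of Legendrian knots.

That the twist knots and the Birman--Menasco knots are transversely nonsimple
was known \cite{OSt,ENV,BM}. The new point is that Khovanov homology detects it.
As in the work of Ozsv\'ath and Stipsicz \cite{OSt}, from which we take the
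idea, the distinction rests on the symmetry group of the knot and not on the
vanishing of a class. We do not decide whether $\psi$ itself is effective.

We define $\upsilon$ and prove Theorem~\ref{thm:inv} in Section~\ref{sec:inv}.
The proof reduces every move to sufficiently positive braids, where the group
containing $\upsilon$ is infinite cyclic. For torus knots this group belongs to
the stable homology studied by Sto\v{s}i\'c \cite{Sto}.
Section~\ref{sec:twist} computes $\upsilon$ for twisted annuli and proves
Theorem~\ref{thm:eff}. Section~\ref{sec:flypes} treats flypes.

\section{The invariant}\label{sec:inv}

We first fix conventions. A \textit{state} of a link diagram is a set $S$ of
crossings, to be given the $1$-resolution, together with a label $1$ or $x$ on
each resulting circle. It carries the exterior product of symbols $\epsilon_c$,
$c\in S$. The differential is $\sum_c\epsilon_c\wedge\partial_c$. Here
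$\partial_c$ merges two circles by multiplying in $\Z[x]/(x^2)$, or splits one by
$1\mapsto1\otimes x+x\otimes1$ and $x\mapsto x\otimes x$. If there are $n_\pm$
positive and negative crossings, the state has
\[
h=|S|-n_-,\qquad q=|S|+n_+-2n_-+\#\{\text{labels }1\}-\#\{\text{labels }x\}.
\]
For a basepoint $p$, the chain map $x_p$ multiplies the label of the circle
through $p$ by $x$. Its image is the reduced complex, with homology
$\rKh^{h,q}$. We do not shift the grading.

A basepoint will always come with a normal vector, which in a diagram points
toward the viewer. Removing a small ball around the basepoint turns a link in
$S^3$ into a tangle with two ends, and rotations of $S^3$ do not change this
tangle. Cobordisms of tangles induce maps on homology, which up to sign depend
only on the isotopy class rel boundary \cite{Kh2,BN}. So an isotopy of based
links, during which the basepoint may move, induces an isomorphism of $\rKh$.
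Up to sign this isomorphism depends only on the homotopy class of the isotopy.
It commutes, up to sign, with the map of any saddle that is carried along and
stays away from the basepoint.

Now let $\beta$ be a word in $\sigma_1^{\pm1},\dots,\sigma_{n-1}^{\pm1}$, with
its closure drawn on $S^2$. We order the letters by their position in the word,
and say that $\sigma_i^{\pm1}$ lies in \textit{column} $i$. The \textit{seam} is
the level at which the end of the word is joined to its start. The basepoint
lies on the seam. Recall that $\psi(\beta)$ is the state in which $S$ is the set
of negative letters and every label is $x$.

For positive letters $c<c'$ we define a state $[c,c']$. Its set $S$ consists of
$c$, $c'$ and the negative letters, and its sign is $\epsilon_c\epsilon_{c'}$
followed by the symbols of the negative letters in order. If $c$ and $c'$ lie in
different columns, every label is $x$. If both lie in column $i$, then strands
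$i$ and $i+1$ form an \textit{outer} circle, which meets the seam, and an
\textit{inner} circle, which does not. We then label the inner circle $1$ and
all others $x$. In both cases $[c,c']$ lies in the reduced complex and has
bidegree $(2,\slk+4)$. Put
\[
\upsilon(\beta)=\sum[c,c'],
\]
summed over all pairs $c<c'$ such that, for some $i$, $c$ is a letter $\sigma_i$
and $c'$ is a letter $\sigma_i$ or $\sigma_{i+1}$.

Two cobordism maps can be read off from the cube. Projecting to the
$0$-resolution of a positive letter maps the complex of
$\beta_1\sigma_i\beta_2$ onto that of $\beta_1\beta_2$. The complex of
$\beta_1\beta_2$ includes into that of $\beta_1\sigma_i^{-1}\beta_2$ as the
$1$-resolution of the negative letter. Each map is, up to sign, a saddle
composed with a Reidemeister I move. We call them \textit{band maps}.

\begin{lemma}\label{lem:cycle}
The chain $\upsilon(\beta)$ is a cycle. Band maps take $\upsilon$ to
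$\pm\upsilon$. On homology, so does the cancellation of adjacent letters
$\sigma_i^{\pm1}\sigma_i^{\mp1}$.
\end{lemma}

\begin{proof}
The claim about band maps is clear from the definition. It lets us assume that
$\beta$ is positive when checking the cycle condition. For a chain
$z=\sum_{c<c'}\epsilon_c\epsilon_{c'}z(c,c')$, that condition is
\begin{equation}\label{eq:cycle}
\partial_c\,z(c',c'')-\partial_{c'}\,z(c,c'')+\partial_{c''}\,z(c,c')=0
\qquad\text{for all }c<c'<c''.
\end{equation}
Take $z=\upsilon$. Suppose the three letters share a column. Let $X$ and $Y$ be
the states whose only label $1$ is on the circle between $c$ and $c'$,
respectively between $c'$ and $c''$. The left side is $Y-(X+Y)+X=0$.

Suppose next that two letters share a column and the third lies in an adjacent
column. Each nonzero term is then the state with all labels $x$. If the third
letter is between the other two, the middle term and exactly one other term are
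nonzero, and they cancel. Otherwise the pair in one column contributes zero, and
the two mixed pairs have equal coefficients and opposite signs. In all remaining
cases every term vanishes.

Finally, the saddle that deletes $\sigma_i$ is isotopic to the saddle that
inserts $\sigma_i^{-1}$ beside it, followed by the cancellation. Both saddles
preserve $\pm\upsilon$, so the cancellation does too.
\end{proof}

Suppose that $\beta$ is positive and $|S|\leq3$. A state whose set $S$ meets
$\rho$ columns has $n-2\rho+|S|$ circles. If it has $u$ labels $1$, its quantum
degree is therefore $\slk+2(\rho+u)$. So in bidegree $(2,\slk+4)$, a state on
two letters from different columns has all labels $x$. A state on two letters
$c<c'$ of one column has a single label $1$. For a chain $z$, write
$t_\inn(c,c')$, $t_\out(c,c')$ and $t_r(c,c')$ for the coefficients of the states
where this label is on the inner circle, on the outer circle, and on another
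strand $r$. Taking $c,c'$ to be the first two letters of column $i$, put
\[
\ell_i(z)=t_\inn(c,c')-t_\out(c,c').
\]
A boundary has $t_\inn=t_\out$, so $\ell_i$ is defined on homology. Clearly
$\ell_i(\upsilon)=1$.

\begin{lemma}\label{lem:positive}
Let $\beta$ be a positive word on $n\geq2$ strands with at least two letters in
each column. Then
\[
\ell=(\ell_1,\dots,\ell_{n-1})\colon\ \rKh^{\,2,\slk+4}(\beta)\to\Z^{n-1}
\]
is injective. If in addition $\sigma_i\sigma_{i+1}\sigma_i\sigma_{i+1}$ is a
subsequence of $\beta$ for each $i\leq n-2$, then $\rKh^{\,2,\slk+4}(\beta)$ is
infinite cyclic and generated by $\upsilon(\beta)$.
\end{lemma}

\begin{proof}
Let $z$ be a cycle. Apply \eqref{eq:cycle} to triples in column $i$. It says
that $t_\out$ and each $t_r$ are simplicial $1$-cocycles on the simplex spanned
by the letters of that column. So each has the form $f(c')-f(c)$. We can cancel
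it by the differential of $\sum_cf(c)\epsilon_c$, with one label $1$ placed on
the merged circle or on strand $r$. (If that circle contains the basepoint,
there is nothing to cancel.) Thus we may assume that $t_\out=t_r=0$ in every
column. Then \eqref{eq:cycle} gives
$t_\inn(c,c')=t_\inn(c,c'')=t_\inn(c',c'')$, so $t_\inn$ is the constant
$\ell_i(z)$ on column $i$.

Suppose that $\ell(z)=0$. Then $z$ involves only pairs from different columns.
By \eqref{eq:cycle}, the coefficient of $\epsilon_b\epsilon_c$ depends only on
the columns of $b$ and $c$. Hence $z$ is a combination of products
$\tau_k\tau_i$ with all labels $x$, where $\tau_i$ is the sum of the
$\epsilon_c$ in column $i$.

These products are boundaries. Resolving one letter of column $i$ leaves $n-1$
circles in a row, separated by the other columns. Label one of these circles $1$
and sum over the letters of column $i$. The differential of this chain is the
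sum of $\tau_k\tau_i$ over the one or two columns $k\neq i$ next to that circle.
So the alternating sum over the circles on the side of column $k$ away from the
basepoint has differential $\pm\tau_k\tau_i$. This proves injectivity.

Now let $c<b<c'<b'$ with $c,c'$ in column $i$ and $b,b'$ in column $i+1$. For a
cycle normalized as above, the four triples give
\[
z(c,b)+z(b,c')=\ell_i,\qquad z(b,c')+z(c',b')=\ell_{i+1},\qquad
z(c,b)=z(c,b')=z(c',b').
\]
Thus $\ell_i=\ell_{i+1}$. The last assertion follows, since
$\ell(\upsilon)=(1,\dots,1)$.
\end{proof}

\begin{proposition}\label{prop:moves}
Each of the following isotopies of based links takes $\upsilon$ to
$\pm\upsilon$:
\begin{enumerate}
\item a braid relation among positive letters;
\item moving the first letter to the end of the word, while the basepoint slides
along its strand to the new seam;
\item the stabilization $\beta\to\beta\sigma_n$, with the basepoint on one of the
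first $n$ strands;
\item a full turn of the normal vector at the basepoint.
\end{enumerate}
In particular, moving the basepoint along any path on the link preserves
$\pm\upsilon$.
\end{proposition}

\begin{proof}
For $n=1$ all classes involved are zero, so let $n\geq2$. Each move involves at
most three letters. It commutes up to sign with band maps performed in the rest
of the word. By Lemma~\ref{lem:cycle}, the claim for a given word therefore
follows from the claim for any word obtained by deleting negative letters from,
and inserting positive letters into, the rest.

In cases (1), (2) and (4), we can arrange in this way that the words before and
after the move both cancel freely to words satisfying all the hypotheses of
Lemma~\ref{lem:positive}. (If the letter moved in (2) is $\sigma_i^{-1}$, insert
$\sigma_i$ at both ends of the rest.) Both groups are then infinite cyclic and
generated by $\upsilon$, and the move is an isomorphism between them.

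In case (3) we can arrange the same for $\beta$. The group for $\beta\sigma_n$
is then infinite cyclic too. It is generated by $\upsilon(\beta\sigma_n)$,
because $\ell_1$ takes the value $1$ on this class.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:inv}]
Free cancellations and moves (1) and (2) generate the braid relations and
conjugation. On a knot, move (2) also brings the basepoint to any desired strand
of the seam. The first assertion now follows from the transverse Markov theorem,
Lemma~\ref{lem:cycle} and Proposition~\ref{prop:moves}. The assertion about
cobordism maps is part of Lemma~\ref{lem:cycle}.

For $\beta\sigma_n^{-1}$, put the basepoint on one of the first $n$ strands. The
$0$-resolution of the last letter is a copy of the diagram of $\beta$, and we
place $\upsilon(\beta)$ there. In each of its terms, the circle that meets the
seam on strand $n$ is labeled $x$. So the differential of this chain is
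$\pm\upsilon(\beta\sigma_n^{-1})$.
\end{proof}

To use Theorem~\ref{thm:inv} we must control all smooth isotopies. Fix a based
knot $K$. If $\beta$ has closure of type $K$, let
$\Upsilon(\beta)\subset\rKh(K)/\pm$ be the set of images of $\upsilon(\beta)$
under all isotopies of based knots from the closure to $K$. Two such sets are
equal or disjoint. By Theorem~\ref{thm:inv}, $\Upsilon(\beta)$ depends only on
the transverse isotopy class.

\begin{lemma}\label{lem:orbit}
The set $\Upsilon(\beta)$ has at most $|\Sym(K)|$ elements.
\end{lemma}

\begin{proof}
Extend two such isotopies to ambient isotopies $F_t$ and $F'_t$. It suffices to
show that they give the same image when $F_1$ and $F_1'$ are isotopic as maps of
pairs. In that case the identity is joined to $F_1^{-1}F'_1$ by a path $G_t$ of
diffeomorphisms that preserve the closed braid. The path of based knots defined
by $F'$ is then homotopic to the concatenation of three paths: one defined by a
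loop in $\Diff(S^3)$, the one defined by $G$, and the one defined by $F$.

By Hatcher's theorem \cite{Hat} the loop can be deformed into $SO(4)$, so it
acts trivially up to sign. The second path moves only the basepoint and its
normal vector, so it preserves $\pm\upsilon(\beta)$ by
Proposition~\ref{prop:moves}.
\end{proof}

\section{Twist knots}\label{sec:twist}

Fix $j,k\geq0$ and put $m=j+k+1$. On $m+1$ strands let
\[
\omega=(\sigma_1\sigma_2\cdots\sigma_j)(\sigma_m\sigma_{m-1}\cdots\sigma_{j+2}),
\]
and let $\omega^*$ be this word read backwards. Define
\[
\gamma=\sigma_{j+1}\,\omega^*\omega\,\sigma_{j+1},\qquad
\alpha_{j,k}=\gamma\,\omega^{-1},\qquad
\beta_{j,k}=\alpha_{j,k}\,\sigma_{j+1}.
\]
The positive word $\gamma$ has two letters in each column. The word
$\alpha_{j,k}$ is quasipositive with $\slk=0$, and $\beta_{j,k}$ has $\slk=1$.
The basepoint will lie on strand $j+1$ or $j+2$.

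Let $A_m$ be the positive alternating diagram whose Seifert graph is a cycle of
length $2m$. This is the $(2,2m)$ torus link with antiparallel strands. By
\cite[\S6.2]{Kh1}, for either choice of component $\rKh(A_m)$ is $\Z$ in each
bidegree $(h,2h)$ with $0\leq h\leq2m-2$ or $h=2m$, and is zero otherwise.
Doubling one edge of the cycle gives the standard diagram of $K_m$, in which the
doubled edge is the clasp.

\begin{lemma}\label{lem:smooth}
The closures of $\alpha_{j,k}$ and $\beta_{j,k}$ are $A_m$ and $K_m$. The
isotopy from $\beta_{j,k}$ to $K_m$ can be chosen to take the bigon between the
last and first letters to the clasp, in the same way for all $j$.
\end{lemma}

\begin{proof}
Let $G_j$ be the tangle formed by strands $1,\dots,j$ and two short arcs of
strand $j+1$. One arc passes through the two letters $\sigma_j$, and the other
through $\sigma_j^{-1}$. We claim that $G_j$ is isotopic to $2j$ half twists
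between these two antiparallel arcs, with all crossings positive. This is
trivial for $j=0$. Suppose that $G_{j-1}\subset G_j$ has already been replaced
by $2j-2$ half twists.

Shade the regions $R,R'$ to the right of the two arcs, and form the Tait graph.
Give an edge conductance $1$ if its $0$-resolution separates the shaded regions,
and $-1$ otherwise. Then $R$ is joined to a third region by a single edge and,
in parallel, by a path of $2j-1$ edges, all of conductance $1$. The letter
$\sigma_j^{-1}$ joins that region to $R'$ and has conductance $-1$. So $G_j$ is
a rational tangle of conductance
\[
\Bigl(\bigl(1+\tfrac1{2j-1}\bigr)^{-1}-1\Bigr)^{-1}=-2j.
\]
Rational tangles are classified by conductance \cite{Con,GK}, and the claim
follows.

The same argument applies on the right of column $j+1$. We obtain the closed
$2$-braid $\sigma_{j+1}^2$ or $\sigma_{j+1}^3$, with $2j$ half twists inserted
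across its left Seifert disk and $2k$ across its right one. The Seifert graph is
a cycle of length $2+2j+2k=2m$, with one edge doubled in the second case. As an
oriented diagram on $S^2$, with its clasp marked, this does not depend on $j$.
\end{proof}

We now compute $\upsilon(\alpha_{j,k})$. By Lemma~\ref{lem:positive}, $\ell$
embeds the group $\rKh^{\,2,\slk(\gamma)+4}(\gamma)$ in $\Z^m$. We write
$e_1,\dots,e_m$ for the standard basis, so that
$\upsilon(\gamma)=e_1+\dots+e_m$. Let $\iota$ be the composite band map from this
group to $\rKh^{\,2,4}(\alpha_{j,k})$.

\begin{lemma}\label{lem:relations}
Let $1\leq i\leq j$. If $i=j$ and the basepoint is on strand $j+1$, then
$e_{i+1}+e_i$ lies in the kernel of $\iota$. In all other cases $e_{i+1}-e_i$
does.
\end{lemma}

\begin{proof}
Let $b<c<c'<b'$ be the letters of $\gamma$ in columns $i$ and $i+1$, so that
$c,c'$ lie in column $i$. Let $E$ be the $0$-resolution of the last letter of
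$\gamma\sigma_i^{-1}$, and let $s$ be the saddle map from the complex of $E$ to
that of $\gamma$. If $y$ is a cycle in the unreduced complex of $E$, then
$x_p\,s(y)$ is a reduced cycle for $\gamma$. It becomes a boundary for
$\gamma\sigma_i^{-1}$, and hence for $\alpha_{j,k}$.

In $E$, strands $i$ and $i+1$ begin with a cup and end with a cap. Reidemeister
II moves remove the pairs $b,c$ and $c',b'$. The result is a split union of two
connected positive diagrams. One has a Seifert circle $O$ that runs along
strands $i+1,i+2$ between $b$ and $b'$. The other has a Seifert circle $U$ that
meets the seam on strand $i+2$.

For a connected positive diagram, consider the oriented resolution with one
label $1$. Sum over all positions of that label, with opposite signs on adjacent
circles. This gives a cycle. Take the tensor product of these cycles for our two
diagrams, with sign $+$ on $O$ and on $U$, and let $y$ be its image in the
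complex of $E$.

The Reidemeister II map has two components \cite[\S4.3]{BN}. One is the identity
onto the resolution that looks like the simplified diagram. The other is, up to
sign, a saddle together with a new circle labeled $1$. Here the identity
components resolve $b$ and $b'$. The saddle components resolve $c$ and $c'$, and
the saddles join $O$ to $U$. Applying $s$, we find that up to an overall sign
\begin{align*}
s(y)={}&\epsilon_b\epsilon_{b'}\;1_\inn\,(1_\out\,x_i+x_\out\,1_i)
+\eta_1\,\epsilon_b\epsilon_{c'}\;1+\eta_2\,\epsilon_c\epsilon_{b'}\;1\\
&+\eta_3\,\epsilon_c\epsilon_{c'}\;1_\out\,(1_\inn\,x_{i+2}+x_\inn\,1_{i+2})+\cdots,
\end{align*}
for some signs $\eta_1,\eta_2,\eta_3$. We show only the labels on strands
$i,i+1,i+2$. In the two middle terms these strands form a single circle. The
omitted terms are supported on the same four resolutions and have a label $1$ on
some other strand.

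Suppose $p$ is on strand $i+2$. Then
\[
x_p\,s(y)=[b,b']+\eta_1[b,c']+\eta_2[c,b']
+\eta_3\,\epsilon_c\epsilon_{c'}\;1_\out\,x_\inn\,x_{i+2}+\cdots.
\]
This is a cycle. Equation \eqref{eq:cycle} for $b<c'<b'$ gives $\eta_1=1$, and
for $b<c<c'$ it gives $\eta_3=\eta_1$. The omitted terms contribute neither to
these equations nor to $\ell$. So the class is $e_{i+1}-e_i$.

If $p$ is on a strand beyond $i+2$, then $i<j$, and $p$ lies on the diagram
containing $U$. The chain $x_py$ is then the same as before up to sign.

The remaining case is $i=j$ with $p$ on strand $i+1$. Now $p$ is on the outer
circle for both $b,b'$ and $c,c'$. The first term of $s(y)$ again contributes
$[b,b']$. The last contributes $[c,c']$ and a state with its label $1$ on strand
$i+2$. So the class is $e_{i+1}+e_i$.
\end{proof}

Reflecting the order of the strands preserves the complexes and permutes the
functionals $\ell_i$. So the reflected statement holds for the columns to the
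right of $j+1$.

\begin{lemma}\label{lem:generator}
If $j\geq1$, then $\iota(e_1)$ generates $\rKh^{\,2,4}(\alpha_{j,k})\cong\Z$. If
$k\geq1$, then so does $\iota(e_m)$.
\end{lemma}

\begin{proof}
By reflection it suffices to treat $j\geq1$. Let $c<c'$ be the two letters
$\sigma_1$, and let $\kappa$ be the letter $\sigma_1^{-1}$. The state $[c,c']$ is
a cycle representing $e_1$. Let $C'$ be the subcomplex of the reduced complex $C$
of $\alpha_{j,k}$ in which $c$ and $\kappa$ have the $1$-resolution.

The quotient $C/C'$ is built from two diagrams. In the first, $c$ has the
$0$-resolution. In the second, $c$ has the $1$-resolution and $\kappa$ has the
$0$-resolution. In both, the tangle $G_1$ has infinite conductance. The
induction in Lemma~\ref{lem:smooth}, now with the path of $2j-1$ edges broken,
shows that $G_j$ does too. So both diagrams are unknots.

In the first diagram all crossings keep their signs, so its homology lies in
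degree $h=0$. In the second, $c'$ becomes a negative kink and the other
crossings keep their signs, so its homology lies in degree $h=1$. Hence
$H^2(C')\to H^2(C)$ is onto.

The diagram of $C'$ is that of $\alpha_{j-1,k}$ with the negative kink $c'$
added. The Reidemeister I map labels the small circle $1$. It identifies
$\rKh^{\,0,0}(\alpha_{j-1,k})\cong\Z$ with $H^{2,4}(C')$ and takes $\psi$ to
$\pm[c,c']$. Finally, $\psi(\alpha_{j-1,k})$ is a generator. Indeed, the braid is
quasipositive, so a cobordism map takes $\psi$ to $\pm\psi$ of the trivial
braid \cite{Pla}, and the latter is a basis element.
\end{proof}

\begin{proposition}\label{prop:annulus}
Let $m\geq2$. Then $\upsilon(\alpha_{j,k})\in\rKh^{\,2,4}\cong\Z$ has absolute
value $|m-2j|$ if the basepoint is on strand $j+1$, and $|m-2j-2|$ if it is on
strand $j+2$.
\end{proposition}

\begin{proof}
Suppose the basepoint is on strand $j+1$. By Lemma~\ref{lem:relations} and its
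reflection, modulo the kernel of $\iota$ we have
\[
e_1\equiv\dots\equiv e_j\equiv-e_{j+1},\qquad e_{j+1}\equiv\dots\equiv e_m.
\]
So $e_1+\dots+e_m\equiv(k+1-j)\,e_{j+1}$, and $e_{j+1}$ maps to a generator by
Lemma~\ref{lem:generator}. For strand $j+2$, reflect to obtain $j+1-k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:eff}]
Let $p$ and $p'$ lie on the two edges of the clasp of $K_m$, corresponding to
strands $j+1$ and $j+2$. Resolving the crossing that corresponds to the last
letter of $\beta_{j,k}$ gives a saddle from $K_m$ to $A_m$. We obtain two maps
\[
\Sigma,\Sigma'\colon\ \rKh^{\,2,5}(K_m,p)\to\Z.
\]
The first is the saddle map. The second slides the basepoint to $p'$ along a
fixed path and then applies the saddle map.

Let $\upsilon_j$ be the image of $\upsilon(\beta_{j,k})$, based on strand $j+1$,
under the isotopy of Lemma~\ref{lem:smooth}. That isotopy commutes with the
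saddle. By Lemma~\ref{lem:cycle} and Propositions~\ref{prop:moves} and
\ref{prop:annulus},
\[
|\Sigma\upsilon_j|=|m-2j|,\qquad|\Sigma'\upsilon_j|=|m-2j-2|.
\]
The difference of the squares is $4(m-2j-1)$, which determines $j$. So
$\upsilon_0,\dots,\upsilon_{m-1}$ are distinct, even up to sign.

For $m\geq2$ the group $\Sym(K_m)$ has order two \cite{Sak}, so each set
$\Upsilon$ has at most two elements. Conjugation by the half twist takes
$\beta_{j,k}$ to $\beta_{k,j}$. Hence
$\Upsilon(\beta_{j,k})=\{\pm\upsilon_j,\pm\upsilon_k\}$ when $j\neq k$. When
$j=k$, the set contains $\pm\upsilon_j$, which lies in none of the other sets.
So the $\lceil m/2\rceil$ braids $\beta_{j,k}$ with $j\leq k$ have pairwise
disjoint sets $\Upsilon$.
\end{proof}

The smallest example is the pair of $4$-braids
\[
\beta_{0,2}=\sigma_1\sigma_2\sigma_3^2\sigma_2\sigma_1\sigma_2^{-1}\sigma_3^{-1}\sigma_1,
\qquad
\beta_{1,1}=\sigma_2\sigma_3\sigma_1^2\sigma_3\sigma_2\sigma_3^{-1}\sigma_1^{-1}\sigma_2,
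\]
which close to the seven-crossing knot $K_3$. On $\Upsilon(\beta_{0,2})$ the pair
$(|\Sigma|,|\Sigma'|)$ takes the values $(3,1)$ and $(1,3)$. On
$\Upsilon(\beta_{1,1})$ it takes the value $(1,1)$.

\section{Flypes}\label{sec:flypes}

The case $m=2$ of Proposition~\ref{prop:annulus} concerns the $3$-braid
\[
\alpha_{0,1}=\sigma_1\sigma_2^2\sigma_1\sigma_2^{-1}.
\]
Its class $\upsilon$ is twice a generator when the basepoint is on strand $1$,
and zero when it is on strand $2$. A negative flype exchanges these two
situations.

\begin{proof}[Proof of Theorem~\ref{thm:flype}]
The flype turns over the box containing $\sigma_{n-1}^v$ and fixes $P$, $Q$ and
the basepoint. So it commutes up to sign with the band maps that reduce $P$ and
$Q$ to single letters $\sigma_{n-2}$ and reduce $v$ to $2$. After these maps the
first $n-3$ strands are split unknots labeled $x$, and we may discard them.

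The first word becomes $\alpha_{0,1}$ based on strand $1$, whose class is
nonzero. The second becomes $\sigma_1\sigma_2^{-1}\sigma_1\sigma_2^2$, also based
on strand $1$. Moving its seam back past $\sigma_1\sigma_2^2$ turns it into
$\alpha_{0,1}$ based on strand $2$, whose class is zero. So the flype does not
preserve $\pm\upsilon$.

If the closure is a knot with trivial $\Sym$, then each set $\Upsilon$ is a
single element by Lemma~\ref{lem:orbit}. We have just shown that the two elements
differ.
\end{proof}

\begin{corollary}
Let $u,w,v-1$ be distinct positive integers whose reciprocals sum to less than
$1$. Suppose that $\sigma_1^u\sigma_2^v\sigma_1^w\sigma_2^{-1}$ closes to a knot.
Then $\upsilon$ distinguishes this transverse knot from the closure of
$\sigma_1^u\sigma_2^{-1}\sigma_1^w\sigma_2^v$.
\end{corollary}

\begin{proof}
The knot is a Montesinos knot with three rational tangles, whose denominators
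are $u$, $w$ and $v-1$. Since these are distinct and their reciprocals sum to
less than $1$, its group of symmetries preserving the orientation of $S^3$ has
order two \cite{BZ}. The second word is a cyclic rotation of the first read
backwards, so the knot is invertible. The nontrivial symmetry therefore reverses
the knot, and $\Sym$ is trivial.
\end{proof}

The examples of Birman and Menasco \cite{BM} have $u=2p+1$, $v=2q$ and $w=2r$,
with $p,q,r>1$ and $p+1\neq q\neq r$. They all satisfy the hypothesis. Thus
$\upsilon$ separates the very pairs on which Plamenevskaya showed that $\psi$
agrees.

\end{document}
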